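\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\sm}{\mathsf m}
\newcommand{\sd}{\mathsf d}
\newcommand{\sx}{\mathsf x}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\Sum}{\sum\nolimits^*}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Logarithmic regularity for $BV$ velocity fields]{Logarithmic regularity and mixing for $BV$ velocity fields. A multiscale approach}
\author{Claude}
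\date{Autonomous unpublished manuscript}

\begin{abstract}
For flows whose velocity gradient is merely integrable, the exponential mixing bound conjectured by Bressan has recently been disproved, and the best general bound in the literature is a tower of exponentials. We show that divergence-free $BV$ fields propagate the $L^1$ modulus of continuity $|\log\eps|^{-\alpha}$ for every $\alpha$ below an explicit exponent $\alpha_d>1/2$, with $\alpha_2=5/9$ and $\alpha_3=21/40$. The estimate is uniform in the diffusivity and gives rates of stability and of convergence in the zero-diffusivity limit. In particular, a planar incompressible flow of cost $K$ cannot mix below the scale $\exp(-K^{9/5+o(1)})$.
\end{abstract}
\maketitle

\section{Introduction}

We study a passive scalar $\theta$ on $\T^d=\R^d/\Z^d$, $d\ge2$, which is stirred by a divergence-free velocity field $u$ and has diffusivity $\kappa\ge0$,
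\begin{equation}\label{eq}
\partial_t\theta+u\cdot\grad\theta=\kappa\Delta\theta,\qquad\theta(0)=\theta_0\in L^\infty(\T^d).
\end{equation}
The only information on $u\in L^1((0,T);BV(\T^d))$ that we wish to use is a bound on its \emph{cost},
\begin{equation}\label{cost}
\int_0^T|Du(t)|(\T^d)\,dt\le K,\qquad K\ge1.
\end{equation}
For $\kappa=0$ the problem is well posed by Ambrosio's extension \cite{Ambrosio} of the DiPerna--Lions theory \cite{DL}. We ask how much regularity of $\theta_0$ survives until time $T$.

If $\grad u\in L^1_tL^p_x$ with $p>1$, the answer is a power of the logarithm of a derivative. This goes back to Crippa and De Lellis \cite{CDL}, and was developed by L\'eger \cite{Leger} and by Bru\`e and Nguyen \cite{BN}. Meyer and Seis \cite{MS} gave a proof by Littlewood--Paley theory, in terms of norms equivalent to
\[
\|\theta\|_{B^{\log,a}}^2=\sum_{\xi\in\Z^d}\log^{2a}(1+|\xi|)\,|\widehat\theta(\xi)|^2 .
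\]
Their estimate is uniform in $\kappa$ and yields rates in the zero-diffusivity limit. Further proofs can be found in \cite{HS1,BCDJ}. All of these arguments use maximal functions, square functions or singular integrals, and none of them applies under \eqref{cost} alone.

Bressan \cite{Bressan} conjectured that \eqref{cost} should still prevent mixing below the scale $e^{-CK}$. This is true if the gradient is measured in a Hardy space \cite{HSSS}, or if $u$ is a shear at every time \cite{Cooperman}. In general it is false: Bou-Rabee and Cooperman \cite{BC} have just constructed planar flows that reach the scale $e^{-K\log K/C}$, and they leave open how much faster mixing can be. The only general lower bound that we know of in the literature is due to Huysmans and Said \cite{HS2}. It is the reciprocal of a tower of exponentials whose height is exponential in $K$.

We prove that a power of the logarithm is propagated at the endpoint as well. Set
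\[
\alpha_d=\frac{d(2d+1)}{2(d+1)(2d-1)}>\frac12,\qquad\text{so that}\quad\alpha_2=\frac59,\quad\alpha_3=\frac{21}{40},
\]
and write $[\theta]_\eps=\sup_{|z|\le\eps}\|\theta(\cdot+z)-\theta\|_{L^1}$. Our main result controls translations, perturbations of the velocity and diffusion at once.

\begin{theorem}\label{T1}
Let $0<\alpha<\alpha_d$. For $i=1,2$, let $\theta^i$ solve \eqref{eq} with a divergence-free field $u^i\in L^1_tBV_x$, diffusivity $\kappa_i\ge0$ and the same datum $\theta_0$. Suppose that $u^1$ satisfies \eqref{cost} and that
\[
|z|+\|u^1-u^2\|_{L^1((0,T)\times\T^d)}+\sqrt{(\kappa_1+\kappa_2)T}\le\eps\le\tfrac12 .
\]
Then, with a constant $C$ depending only on $d$ and $\alpha$,
\[
\|\theta^1(T)-\theta^2(T,\cdot+z)\|_{L^1}\le\frac{CK}{|\log\eps|^{\alpha}}\|\theta_0\|_{L^\infty}+C[\theta_0]_{\eps^{1/4}}.
\]
If $\kappa_1=\kappa_2$, the square root may be omitted from the hypothesis.
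\end{theorem}

By the solution of \eqref{eq} we mean the limit of the solutions for mollified velocities. The limit exists by the smooth case of Theorem \ref{T1}, and for $\kappa=0$ it is Ambrosio's solution. By \cite{BC}, the theorem is false for $\alpha=1$. We do not claim that $\alpha_d$ is optimal.

The next two statements are endpoint counterparts of the results of \cite{MS}.

\begin{theorem}\label{T2}
Let $0<2a<\alpha<\alpha_d$. There is a constant $C$ depending only on $d$, $a$ and $\alpha$ such that, under \eqref{cost} and for every $\kappa\ge0$,
\[
\|\theta(T)\|_{B^{\log,a}}\le CK^{a/\alpha}\|\theta_0\|_{L^\infty}+C\|\theta_0\|_{B^{\log,a}}.
\]
\end{theorem}

\begin{theorem}\label{T3}
Let $0<\alpha<\alpha_d$ and $\theta_0\in BV\cap L^\infty$, and assume \eqref{cost}. Let $\theta^\kappa$ and $\theta$ be the solutions with and without diffusion, where $0<\kappa T\le1/4$. Then
\[
\|\theta^\kappa(T)-\theta(T)\|_{L^2}^2+\kappa\int_0^T\|\grad\theta^\kappa\|_{L^2}^2\,dt\le\frac{C(d,\alpha,\theta_0)K}{|\log\kappa T|^\alpha}.
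\]
\end{theorem}

For Bressan's problem, the tower is replaced by a single exponential.

\begin{theorem}\label{T4}
Let $0<\alpha<\alpha_d$ and $\kappa=0$, and assume \eqref{cost}. If $\theta_0\in BV\cap L^\infty$ is mean-free and nonzero, then
\[
\|\theta(T)\|_{\dot H^{-1}}\ge\exp\big(-C(d,\alpha,\theta_0)K^{1/\alpha}\big).
\]
If the flow carries one half of the torus to a set that fills between one and two thirds of every ball of radius $\eps\le1/2$, then $|\log\eps|^\alpha\le C(d,\alpha)K$.
\end{theorem}

Let us describe the proof. We regard a tracer with values in $[0,1]$ as a fuel. For a large number $M$, every unit of strain $|\grad u|$ burns an amount $1/M$ of the nearest fuel, so that only $K/M$ is lost in total. Among the roughly $|\log\eps|$ dyadic scales we select about $L$ consecutive ones, across which the cost of the mollified velocity hardly changes and very little strain is unsupplied. In this window there are two ways to invade clean fluid. Fuel may enter its interior in small droplets, which an isoperimetric effect makes expensive. Otherwise the clean fluid stays nearly rigid and is eroded along a Lipschitz front. A shear concentrated on the front is seen by all scales at once, and this kind of sharing drives the example in \cite{BC}. But such a shear does not bring fuel to the front, because the fuel lies on one side of it. Transport across the distance $h$ needs strain at distance about $h$ from the front, and these layers are essentially disjoint. This gains a factor $L$.

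Several ingredients have precedents. Anisotropic kernels adapted to $Du$ were used by Bouchut \cite{Bouchut} and Ambrosio \cite{Ambrosio}. The pigeonhole argument for the $L^1$ norms of mollified gradients is that of \cite{HS2}. Lemma \ref{L3} below is a quantitative form of Alberti's rank-one theorem \cite{Alberti}, and its proof uses the ellipticity idea of De Philippis and Rindler \cite{DPR}.

\medskip
\emph{Organization of the paper.} Section \ref{S2} collects estimates for velocity fields at a fixed time. In Section \ref{S3} we state the main proposition and show that clean fluid is rarely broken up. Its erosion is estimated in Section \ref{S4}. The theorems are deduced in Section \ref{S5}.

\medskip
\emph{Notation.} $Q_r(x)$ is the cube with center $x$ and side $r$, and $g_r(x)$ is the mean of a function $g$ over it. Dyadic numbers are integer powers of $2$. A matrix $A$ has singular values $s_1\ge s_2\ge\dots$, Frobenius norm $|A|$ and nuclear norm $|A|_*=\sum s_i$. We write $D_t=\partial_t+u\cdot\grad$, and $\iint$ for space-time integrals. In Sections \ref{S2}--\ref{S4}, $C$ denotes dimensional constants, $\sigma$ is a small dyadic dimensional constant, $\eta$ is the reciprocal of a fixed integer, and $M$ is large. We write $X\lesssim Y$ if $X\le(\log M)^PY$ for some $P$ independent of $M$ and of the data. A quantity is \emph{negligible} if it is $O(M^{-P})$ for every $P$.

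\section{Almost polarized velocity gradients}\label{S2}

Put $b_0=2^{\lceil\log^2M\rceil}$, so that $1/b_0$ is negligible. Truncating an exponential, we find a Lipschitz function $k_0:[0,\infty)\to[0,1]$ with
\begin{equation}\label{k0}
k_0=1\text{ on }[0,\tfrac23],\qquad k_0=0\text{ on }[1,\infty),\qquad|k_0'|\lesssim k_0+b_0^{-1}.
\end{equation}
For a smooth vector field $v$ and a cube $Q$, we define the mass, the defect and the excess by
\[
\sm(Q)=\int_Q|\grad v|_*,\qquad\sd(Q)=\sm(Q)-\Big|\int_Q\grad v\Big|_*,\qquad\sx(Q)=\sm(Q)-s_1\Big(\int_Q\grad v\Big),
\]
adding $v$ as an argument when necessary. The defect is the minimum of $\int_Q(|\grad v|_*-O:\grad v)$ over orthogonal matrices $O$. The excess is the minimum of $\int_Q(|\grad v|_*-a\cdot\grad v\,n)$ over unit vectors $a,n$. The integrands are nonnegative, so $\sd$ and $\sx$ are increasing and superadditive. We begin with the algebra behind the excess.

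\begin{lemma}\label{L1}
Let $a,n$ be unit vectors, $P_a,P_n$ the projections onto $a^\perp,n^\perp$, and $\psi=|A|_*-a\cdot An$. Then $E=A-(a\cdot An)\,a\otimes n$ satisfies $|E|^2\le2|A|\psi$, and $|P_aAP_n|\le\psi$. If moreover $\tr A=0$, $\lambda\ge1$, $C^{-1}\le n\cdot\xi\le C$ and $|\xi|\le C\lambda$, then
\[
\tfrac12(n\cdot\xi)|A|\le a\cdot A\xi+C\lambda^2\psi,\qquad\lambda^{-1}|A\xi|+|n\cdot A\xi|\le C(\lambda^{-1}|A|+\lambda\psi).
\]
\end{lemma}

\begin{proof}
Let $s=a\cdot An$. The first two claims follow from $|A|-s\le\psi$, $|E|^2=|A|^2-s^2$ and $|A|_*\ge|s|+|P_aAP_n|_*$. If $\tr A=0$, then $|s\,a\cdot n|\le C|E|$, and so $|n\cdot An|\le C|E|$. For a unit vector $\tau\perp n$ we have $|A\tau|\le|E|$ and $|n\cdot A\tau|\le|a\cdot n||E|+\psi\le C\psi$. Indeed, the last bound is trivial if $\psi\ge|A|/2$, and otherwise $s\ge|A|/2$. Now decompose $\xi$ along $n$ and $n^\perp$ and apply Young's inequality to $|E|\le(2|A|\psi)^{1/2}$.
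\end{proof}

A field without defect is monotone up to an orthogonal matrix, and hence locally bounded. Part a) of the next lemma is a stable version of this classical fact. Part b) says that polarized strain spreads along hyperplanes.

\begin{lemma}\label{L2}
a) For $0\le g\le1$, $V_0\in\R^d$ and concentric cubes,
\[
\int_{Q_{3r}}g|v-V_0|\le Cr^{-d}\int_{Q_{3r}}g\int_{Q_{7r/2}}|v-V_0|+C\Big(\int_{Q_{3r}}g\Big)^{1/d}\sd(Q_{4r}).
\]
b) Let $|A|=1$, let $n$ be a unit vector with $|An|=s_1(A)$, and put $\phi=|\grad v|-A:\grad v$. If $\xi\perp n$ and $|\xi|\le Cr$, then
\[
\int_{B(x,r)}|\grad v|\le C\int_{B(x+\xi,2r)}|\grad v|+C\int_{B(x,|\xi|+2r)}\phi .
\]
\end{lemma}

\begin{proof}
a) Let $O$ be optimal for $\sd(Q_{4r})$, and put $V=O^T(v-V_0)$ and $\phi=|\grad V|_*-\tr\grad V$. Testing $\grad V$ with the reflection $I-2\xi\otimes\xi$ gives $\xi\cdot\grad V\xi\ge-\phi/2$ for unit vectors $\xi$. For $x'$ within $r/100$ of $x+\frac r{10}\frac{V(x)}{|V(x)|}$, integration along $[x,x']$ thus gives $|V(x)|\le2|V(x')|+\int_{[x,x']}\phi$. Averaging in $x'$,
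\[
|V(x)|\le Cr^{-d}\int_{Q_{7r/2}}|V|+C\int_{Q_{4r}}\frac{\phi(z)}{|x-z|^{d-1}}\,dz .
\]
It remains to use $\int g(x)|x-z|^{1-d}dx\le C(\int g)^{1/d}$.

b) Write $\grad v=A|\grad v|+E$, where $|E|^2=2|\grad v|\phi$, and let $a=An/|An|$. The identity $\partial_\xi\partial_n(a\cdot v)=\partial_n\partial_\xi(a\cdot v)$ reads
\[
s_1(A)\,\partial_\xi|\grad v|=\partial_n(a\cdot E\xi)-\partial_\xi(a\cdot En),\qquad s_1(A)\ge d^{-1/2}.
\]
Let $\zeta$ be a cut-off between $B(x,r)$ and $B(x,2r)$. By the Cauchy--Schwarz inequality, $G(s)=\int|\grad v|\,\zeta^2(\cdot-s\xi)$ satisfies $|G'|\le CG^{1/2}(\int\phi)^{1/2}$ on $[0,1]$. This proves the claim.
\end{proof}

We call a set $F$ \emph{$\rho$-thin} if there is a direction such that, for all $s\ge\rho$, the $s$-neighborhood of $F$ meets each line in that direction in a set of diameter at most $Cs$. Near thin sets, the defect controls the excess linearly.

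\begin{lemma}\label{L3}
Divide a cube $Q_0$ of side $b\rho$ into cubes $Q$ of side $\rho$, where $b$ is dyadic and $\log b\ge\log^{15}M$. Let $Y\subset Q_0$ be the set of points within $b_0^{-10}s$ of the boundary of a dyadic subcube of some side $s\ge\rho$. If $F$ is $\rho$-thin, then
\[
\sum_{Q\cap F\ne\emptyset}\sx(Q)\le2\sd(Q_0)+b_0^{-1}\sm(Q_0)+b_0^4\,\sm(Y).
\]
\end{lemma}

\begin{proof}
\emph{One round.} Let $J=\lceil\log^{10}M\rceil$. Consider a dyadic subcube $Q$ of side $t_0\ge b_0^{100(J+2)}\rho$ with $\sx(Q)=\beta^2\sm(Q)$ and $\beta\ge b_0^{-1}$, and put $t_i=b_0^{-100i}t_0$. We claim that for some $i\le J$, the subcubes $Q''$ of side $t_{i+2}$ that meet $F$ satisfy
\begin{equation}\label{round}
\sum_{Q''}\sqrt{s_1s_2}\Big(\int_{Q''}\grad v\Big)\le\frac C{\log M}\Big(\sqrt{\sm\sx}(Q)+b_0^3\,\sm(Y\cap Q)\Big).
\end{equation}
Let $a,n$ be optimal for $\sx(Q)$, let $T_a=a\otimes a+\beta^{-1}P_a$, and set $B=T_a\grad v\,T_n$. Then $B$ is a gradient in the variable $T_n^{-1}x$. We have $|B|\le b_0^2|\grad v|$, and $\int_Q|B|\le C\sm(Q)$ by Lemma \ref{L1}. Let $B_i$ be the average of $B$ on the cubes of side $t_i$. Since $\int_Q|B_i|$ increases with $i$, we find $i\le J$ with $\int_Q(|B_{i+2}|-|B_i|)\le C\sm(Q)/J$. Hence
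\[
B_{i+2}=gA+E,\qquad g=|B_{i+2}|,\qquad\int_Q|E|\le CJ^{-1/2}\sm(Q),
\]
where $A=B_i/|B_i|$ is a constant unit matrix on each cube $Q'$ of side $t_i$.

Let $g^{(t)}$ be a standard mollification of $g$ at scale $t$ in the variable $T_n^{-1}x$, where $t_{i+1}\le t\le b_0^{-20}t_i$. Against such kernels, $B$ may be replaced by $B_{i+2}$ with relative error $Cb_0^{-100}$. In coordinates that diagonalize $A$, the curl-free condition reads $s_l(A)\partial_kg=\partial_lE_{lk}-\partial_kE_{ll}$ for $k\ne l$, up to this error. For each $k$ we can take $l\in\{1,2\}$. Therefore, away from the boundary of $Q'$,
\[
s_2(A)\,\|t\,\partial_tg^{(t)}\|_{L^1}\le C\int_{Q'}\big(|E|+b_0^{-1}|B|\big).
\]
For the smallest $t$, the mass of $g$ on the sets $Q''\setminus Y$ is at most the mass of $g^{(t)}$ on the $Cb_0t_{i+1}$-neighborhood of $F$. For the largest $t$, the latter is at most $b_0^{-1}\int_{Q'}g$ by thinness. We integrate in $t$, sum over $Q'$ and use $s_2(B_{i+2})\le gs_2(A)+|E|$. This gives
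\[
\sum_{Q''}s_2\Big(\int_{Q''}B\Big)\le C(\log M)^{-3}\sm(Q)+Cb_0^2\,\sm(Y\cap Q).
\]
Now $s_1s_2$ is the operator norm on $2$-vectors, so $s_1s_2(\int\grad v)\le\beta^2s_1s_2(\int B)$. The Cauchy--Schwarz and Young inequalities give \eqref{round}.

\emph{Iteration.} Let $Z(Q)\le\sx(Q)$ be the part of the sum in the lemma that lies in $Q$. We show that
\[
Z(Q)\le2\sd(Q)+2^{-k}\sqrt{\sm\sx}(Q)+b_0^{-2}\sm(Q)+kb_0^3\,\sm(Y\cap Q)
\]
if the side of $Q$ is at least $b_0^{100k(J+2)}\rho$. This is clear if $k=0$ or $\sx(Q)\le b_0^{-2}\sm(Q)$. Otherwise consider the cubes $Q''$ from \eqref{round}. If $\sx(Q'')\le2\sd(Q'')$, then $Z(Q'')\le2\sd(Q'')$. If not, the integral of $\grad v$ over $Q''$ has $s_1\ge\sm(Q'')/C$ and $s_2\ge\sx(Q'')/C$, and we use the case $k-1$. Summing with the help of \eqref{round} closes the induction. Finally, take $k=1+\log_2b_0$.
\end{proof}

The last lemma of this section compares the velocity in a flat box with the mean velocity above it. Let $a,n,e$ be unit vectors with $n\cdot e\le-\sigma/10$, and let $\Lambda\ge1$. We think of $e$ as pointing downwards and write
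\[
x=\Lambda x'-x_de,\quad x'\in n^\perp,\qquad\|x\|=\max(|x'|,|x_d|).
\]
Thus $\|x\|$ is comparable to $\Lambda^{-1}|x|+|n\cdot x|$. Let $\langle g\rangle$ be the mean of $g$ over $\{\|x\|\le30\}$, and let $\bar v$ be the mean of $v$ over $\{\|x+4e\|\le1\}$. Define the potential
\[
Ig(x)=\int_{\cK}g(x-\xi)|\xi|^{1-d}\,d\xi,\qquad\cK=\Big\{0<|\xi|\le11:\ \Big|\frac\xi{|\xi|}-e\Big|\le\frac\sigma{10}\Big\}.
\]
It only involves a narrow cone \emph{above} $x$.

\begin{lemma}\label{L4}
Let $\div v=0$ and $\psi=|\grad v|_*-a\cdot\grad v\,n$. There are $J(x),\bar J(x')\ge0$ such that, for $\|x\|\le1$ and $1\le\lambda\le\Lambda$,
\begin{align}
\|v(x)-\bar v\|&\lesssim\Lambda^{-1}\min\big\{I|\grad v|(x),\langle|\grad v|\rangle\big\}+\Lambda J(x),\label{pa}\\
\|v(x)-\bar v\|&\lesssim\lambda^{-1}I|\grad v|(x)+\lambda I\psi(x)+\Lambda\bar J(x'),\label{pb}\\
\Lambda^{1-d}\int_{\|\cdot\|\le1/4}|\grad v|&\lesssim I|\grad v|(x)+\Lambda^2J(x)\qquad\text{if }x_d\le-\tfrac38.\label{pc}
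\end{align}
Moreover $\int_{-1}^1J\,dx_d\lesssim\bar J$, and for $0\le G\le1$ on $\{|x'|\le1\}$,
\begin{equation}\label{pd}
\int G\bar J\,dx'\lesssim\Big(\Big(\int G\,dx'\Big)^{\frac1{d-1}}+b_0^{-1}\Big)\langle\psi\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Consider a polygonal path in $\{\|x\|\le30\}$ with at most three edges. Suppose that each edge is parametrized by $[0,1]$ and raises $x_d$ by at least $1/8$. Lemma \ref{L1} with $\lambda=\Lambda$ gives
\begin{equation}\label{path}
\int_{\rm path}\big(\|\dot v\|+\Lambda^{-1}|\grad v|\big)\le C\Lambda^{-1}|v({\rm end})-v({\rm start})|+C\Lambda\int_{\rm path}\psi .
\end{equation}
Let $y$ be uniformly distributed in $\{\|y\|\le1\}$. Let $z=\Lambda z'-z_de$ be independent of $y$ and uniform in $\{|\Lambda z'|,|z_d|\le\sigma/100\}$. Put $\tilde x=x-e+z$ and $x^*=x-10e+z$. The expected integral of a function $g\ge0$ over $[x,\tilde x]$ or $[x,x^*]$ is at most $CIg(x)$.

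For \eqref{pa}, average \eqref{path} over the paths $(x,y-4e,x^*)$ and $(y+4e,x,y-4e)$. For \eqref{pb}, use Lemma \ref{L1} with the given $\lambda$ on $[x,\tilde x]$, and then the path $(\tilde x,y-4e,x^*)$. For \eqref{pc}, use $(x,p,p-e/2,x^*)$ with $p$ uniform in $\{|p'|\le1/4,\ p_d=-1/4\}$.

To bound the expected integrals of $\psi$, let $\Psi(x)=\int_{\|\xi\|\le30}\psi(\xi)\|\xi-x\|^{1-d}d\xi'd\xi_d$. They are at most a constant times $J(x)=\Psi(x)+\mathbb E\Psi(x^*)$ in the cases \eqref{pa} and \eqref{pc}. In the case \eqref{pb}, they are at most a constant times $\mathbb E(\Psi(\tilde x)+\Psi(x^*))\le C\bar J(x')$, where
\[
\bar J(x')=\int_{-30}^{30}\big(\Psi(x',s)+\mathbb E\Psi(x'+z',s)\big)\,ds .
\]
The vertical integral of $\|\xi\|^{1-d}$ is at most $C|\xi'|^{2-d}$ for $d\ge3$, and $C\log(C/|\xi'|)$ for $d=2$. This implies \eqref{pd}.
\end{proof}

\section{Rigidity of the clean fluid}\label{S3}

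Let $1\le K\le M$, and fix the parameters
\begin{equation}\label{par}
\gamma=M^{-\eta},\qquad D=M^{\frac2{d(2d+1)}},\qquad L=D^{d-\frac12},\qquad\Delta=KM^{\frac1d-2}.
\end{equation}
They satisfy $DL=M^{1/d}$ and $D\le L$. We call a quantity \emph{small} if it is $\lesssim\gamma^{-C}K/M$ with $C$ independent of $\eta$. Thus $L\Delta\le M^{1-1/d}\Delta=K/M$ is small.

We work between a dyadic scale $\ell\le1/4$ and $\ell_-=2^{-L'}\ell$, where $L'=\lceil(10+1/\eta)L\rceil$. Let $u$ be smooth and divergence-free, with strain $\mu=|\grad u|$ and $\iint\mu\le K$. We assume that there are a fuel density $0\le f\le1$, functions $c,w\ge0$, a field $j$ and a number $0<\vartheta\le\ell_-^d$ such that
\begin{gather}
D_tf=-c+\div j,\qquad\iint|j|\lesssim M\ell_-,\label{H1}\\
\mu\le Mc+w\ \text{ on }\ \cU=\Big\{(t,x):\int_{B(x,\ell/2)}f>\vartheta\Big\},\qquad\iint w\lesssim\Delta,\label{H2}\\
\iint\big(|\grad u|-|\grad u_\ell|\big)+\iint\big(|\grad u|_*-|\grad u_\ell|_*\big)\lesssim\Delta.\label{H3}
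\end{gather}
Under these hypotheses, the fuel hardly spreads.

\begin{proposition}\label{P1}
There is $r\in[\ell_-,\ell]$ such that
\[
|\{x:f(0)=0\text{ on }B(x,\ell)\}|\le|\{x:f_r(T,x)\le1/M\}|+\text{small}.
\]
\end{proposition}

The proof occupies this section and the next one. For dyadic $s\le r$, the field $u_r$ is an average of translates of $u_s$. Hence $\mathcal N(r)=\iint|\grad u_r|_*$ decreases along dyadic $r$, and
\begin{equation}\label{tel}
r^{-d}\iint\sd(u_s,Q_r(x))\le\mathcal N(s)-\mathcal N(r)+CKs/r .
\end{equation}
Put $r_*=2^L\ell_-$. For dyadic $r\in[\sigma^3r_*,2^{-L}\ell]$ define
\[
\beta_r(x)=\gamma^{-10}\Big(M^{1-\frac1d}r^{-d}\sd(u_{r/b_0},Q_{4r}(x))+\frac Mr|j|_{4r}(x)\Big),\qquad\omega_r=\mu_{4r}+\beta_r,
\]
and $\beta_r^*(x)=\sup_{B(x,\sigma^{-3}r)}\beta_r$. Since the defect increases with the cube, \eqref{H1}, \eqref{H3} and \eqref{tel} show that $\sum_r\iint\beta_r^*$ is small. We can therefore fix a dyadic $R\in[2^{-2L}\ell,2^{-L}\ell]$ for which $L\sum_{\sigma^3R\le r\le R}\iint\beta_r$ is small. From now on, sums over $r$ are over dyadic numbers in $[\sigma^3r_*,R]$.

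An \emph{$r$-trajectory} is a solution of $\dot y=u_r(t,y)$. We integrate over $r$-trajectories with the Lebesgue measure, which their flow preserves. For each of them, divide $[0,T]$ into consecutive \emph{periods} on which $\int\omega_r(t,y)\,dt=\gamma$, the last one possibly being shorter. The mean number of periods is at most a power of $M$. We call $y$ \emph{clean} at a time when $\int_{Q_{4r}(y)}f\le\vartheta$. We call it \emph{quiet} at time $t$ if it was clean at some time $s\le t$ in the current or the preceding period.

\begin{lemma}\label{L5}
Let $I$ be a period of an $r$-trajectory $y$, let $I^-$ be the preceding one, if any, and let $I^q$ be the set of quiet times in $I$. Then
\[
\sup_{I^q}f_{2r}(t,y)+\int_{I^q}c_{2r}(t,y)\,dt\lesssim\frac{\gamma^{10}}M\int_{I^-\cup I}\beta_r(t,y)\,dt+b_0^{-1}.
\]
In particular, $f_{2r}(t,y)\le\gamma^{10}/M$ whenever $y$ is quiet.
\end{lemma}

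\begin{proof}
Let $k(x)=r^{-d}k_0(2|x-y|_\infty/3r)$ and $m=\int fk+b_0^{-1}$. We test \eqref{H1} with $k$ and replace $u$ by $u_{r/b_0}$, at a cost $\lesssim b_0^{-1}\mu_{4r}(y)$. By \eqref{k0}, Lemma \ref{L2} a) with $V_0=\dot y$, and the Poincar\'e inequality,
\[
\dot m+\int ck\lesssim m\,\mu_{4r}(y)+m^{1/d}r^{-d}\sd(u_{r/b_0},Q_{4r}(y))+r^{-1}|j|_{4r}(y).
\]
Integrate from the first clean time in $I^-\cup I$, at which $m\le2b_0^{-1}$. The first term on the right is absorbed into $\sup m$, because $\int\mu_{4r}\,dt\le2\gamma$. After Young's inequality, the second contributes $(\int r^{-d}\sd\,dt)^{d/(d-1)}$. This is at most $M^{-1}(\gamma^{10}\int\beta_r\,dt)^{d/(d-1)}\le M^{-1}\gamma^{10}\int\beta_r\,dt$.
\end{proof}

With a standard mollifier $\zeta_r$ supported in $Q_r(0)$, we set
\[
q_r(t,x)=\int_{y\text{ quiet}}\zeta_r(x-y(t))\,dy,\qquad\mu^r=\mathbf 1_{\cU}\,\mu\,\frac{|\{y\text{ quiet}:y(t)\in Q_{2r}(x)\}|}{(2r)^d}.
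\]
Then $\mathbf 1_{\cU}q_r\mu\le C\mu^r$. By \eqref{H2} and Lemma \ref{L5}, $\iint\mu^r\lesssim\Delta+\iint\beta_r$. Consequently,
\begin{equation}\label{int}
\sum_r\iint\mu^r\qquad\text{and}\qquad L\sum_{r\ge\sigma^3R}\iint\mu^r\qquad\text{are small.}
\end{equation}

We now follow the clean fluid by means of star-shaped test bodies. Let $e_0,\dots,e_d$ be the unit vectors that point from the vertices of a regular simplex to its center. A point $x$ is \emph{safe} if $\int_{B(x,\ell/4)}f\le\vartheta$. A \emph{star} is a tuple of trajectories $X_0,\dots,X_d$ of $u$, called its \emph{tips}, with two properties. First, $X_0$ is safe at time $0$. Second, at the last time $t_0\in[0,T]$ when $X_0$ is safe,
\[
|X_i+Re_i-O|\le\sigma^2R\quad\text{for all }i,\qquad\text{where }O=X_0+Re_0 .
\]
We say that the star is born at $t_0$. Stars are measured with the Lebesgue measure on $(\T^d)^{d+1}$ divided by $|B(0,\sigma^2R)|^d$. Their total mass is the measure of the points that are safe at time $0$. Define
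\[
\cC_i(s)=\bigcup_{0<\lambda\le R}B(\lambda e_i,s\lambda),\qquad Z(s)=B(O,20sR)\cup\bigcup_i\big(X_i+\cC_i(s)\big).
\]
Let $\varrho(x)=\min_i|x-X_i|$, and let $r(x)$ be the dyadic number in $[\sigma^2\varrho(x),2\sigma^2\varrho(x))$. The strain at a tip and in the body are recorded by
\[
\omega_*(x)=\frac1{r_*}\int_{B(x,2r_*)}\frac{\mu(z)\,dz}{|x-z|^{d-1}},\qquad\Omega=\int_{Z(2\sigma)\cap\{\varrho\ge r_*\}}\frac\mu{\varrho^d}+\sum_{i,r}\beta_r^*(X_i).
\]
A star is \emph{alive} at $t\ge t_0$ if both $\int_{t_0}^t\Omega$ and $\int_{t_0}^t\sum_i\omega_*(X_i)$ are less than $\gamma^2$. For $t>t_0$, the ball $B(X_0,\ell/4)$ lies in $\cU$.

\begin{lemma}\label{L6}
Let a star be alive at time $t$. On $[t_0,t]$, the differences $X_i-X_0$ change by at most $C\gamma^2R$. Let $x\in Z(\sigma)$ have $\varrho(x)\ge r_*/2$ and nearest tip $X_i$, and put $r=r(x)$. Then every $r$-trajectory with $y(t)\in Q_{4r}(x)$ is clean at $t_0$ and satisfies
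\[
\int_{t_0}^t\big(r^{-1}|\dot y-\dot X_i|+\omega_r(y)\big)\le C\gamma^2 .
\]
In particular it is quiet on $[t_0,t]$, and we have $q_r(t,x)=1$ and $f_{2r}(t,x)\le\gamma^{10}/M$.
\end{lemma}

\begin{proof}
As long as the star keeps its shape up to $2\sigma^2R$, a ball in $Z(2\sigma)$ of radius comparable to $\varrho$ is joined to $B(X_i,r_*)$ by a chain of overlapping balls in $Z(2\sigma)$ with geometrically decreasing radii. By the Poincar\'e inequality, the mean of $u$ over it differs from $u(X_i)$ by at most $C\varrho(\Omega+\omega_*(X_i))$. For the central ball this applies to every tip, and the first claim follows by continuity. Next apply it to $Q_r(y)$ and argue by continuity backwards from $t$. We find that $Q_{4r}(y)$ stays in $Z(2\sigma)$, where $\omega_r(y)\le C(\Omega+\omega_*(X_i))$. Finally, $y$ is clean at $t_0$ because $X_0$ is safe.
\end{proof}

It follows that, at any time, the $i$-th tips of the living stars have density at most $C$. The next lemma shows that stars are essentially destroyed only through their tips.

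\begin{lemma}\label{L7}
The integral of $\Omega$ over all stars and their lifetimes is small.
\end{lemma}

\begin{proof}
The terms $\beta_r^*$ have already been estimated. Fix a time. Cover $\T^d$ by boundedly overlapping cubes $Q$ of side $CR$, and assign to each living star one that contains its $10R$-neighborhood. Let $A_Q$ be a unit matrix in the direction of $\int_Q\grad u$, and put $\phi=\sum_Q\mathbf 1_Q(\mu-A_Q:\grad u)$. The Frobenius defect also increases with the cube. Averaging over larger cubes and using \eqref{H3}, we get $\iint\phi\lesssim\Delta$.

Consider a living star, and let $n$ belong to its matrix $A_Q$ as in Lemma \ref{L2} b). Call $X_i$ \emph{parallel} if $|n\cdot e_i|<10\sigma$. Let $z\in Z(2\sigma)$ have $\varrho(z)\ge r_*$, and suppose that $z$ is not within $\sigma^2R$ of a parallel tip. We claim that the hyperplane $\Pi=z+n^\perp$ contains the center of a ball in $Z(\sigma)\cap\{\varrho\ge r_*/2\}$ of radius $\varrho(z)/C$, which lies within $C\varrho(z)$ of $z$ and on which $\varrho$ is comparable to $\varrho(z)$.

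Suppose first that $z\in B(X_i+\lambda e_i,2\sigma\lambda)$ with $\lambda\le R/2$. If $X_i$ is not parallel, $\Pi$ meets the axis within $\lambda/5$ of $X_i+\lambda e_i$. If $X_i$ is parallel, $\Pi$ meets $B(O,12\sigma R)$. In all remaining cases $z$ lies in the simplex with vertices $X_i+Re_i/4$. Then $\Pi$ meets one of the segments that join $O$ to these vertices. This proves the claim.

On such a ball, Lemma \ref{L6} gives $\mu(x)=\mu^{r(x)}(x)$. By Lemma \ref{L2} b) and a covering argument, the integral in $\Omega$ is at most
\[
C\sum_{i,r}(\mu^r+\phi)_{Cr}(X_i)+C\sum_{X_i\text{ parallel}}\ \sum_{r\le4\sigma^2R}\mu_r(X_i).
\]
The tips have bounded density and there are $\lesssim L$ scales. So the first sum has a small integral, by \eqref{int}. At each time, the integral of the second sum is $\lesssim L\int_G\mu$, where $G$ is the $\sigma R$-neighborhood of all parallel tips. For such a tip, Lemma \ref{L2} b) moves $B(X_i,3\sigma R)$ into $B(O,20\sigma R)$. Summing over a maximal $\sigma R$-separated set of parallel tips gives $\int_G\mu\le C\int(\phi+\sum_{r\ge\sigma^3R}\mu^r)$. The second part of \eqref{int} completes the proof.
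\end{proof}

Give each living star the weight $\exp(-\gamma^{-3}\int_{t_0}^t\sum_i\omega_*(X_i))$. Let $p_i(t,x)\le C$ be the weighted density of the $i$-th tips, and set
\[
\nu_i=\gamma^{-3}\omega_*p_i .
\]
The weight lost during lifetimes is $\sum_i\iint\nu_i\le1$. Stars that die through $\omega_*$ have negligible weight, and those that die through $\Omega$ have small mass by Lemma \ref{L7}. A star alive at time $T$ has $r(O)=\sigma^2R$ and $f_{2\sigma^2R}(T,O)\le1/M$, and the density of $O$ is at most one. Hence Proposition \ref{P1} follows once we know that each $\iint\nu_i$ is small.

\section{Erosion of the clean fluid. Proof of Proposition \ref{P1}}\label{S4}

We fix $i$ and drop it from $e_i$, $\cC_i$, $p_i$ and $\nu_i$. Let $E(t)$ be the set of $i$-th tips of the stars alive at time $t$. The smallness of $\iint\nu$ is the case $W=1$, $l=4+1/\eta$ of the following statement, in which each step gains a factor $\gamma$.

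\begin{proposition}\label{P2}
Let $0\le l\le4+1/\eta$ be an integer, $S_l=\gamma^{4-l}$ and $r_l=2^{(l+1)L}r_*$. Suppose that $0\le W\le1$, that $|\grad W|\le1/r_l$, and that $D_tW$ is a measure whose mass satisfies $\log(2+\|D_tW\|)\lesssim1$. Then
\[
\iint W\nu\le\frac1{S_l}\iint W\mu+\text{small}.
\]
\end{proposition}

\begin{proof}
For $l=0$ this follows from $\nu\le C\gamma^{-3}\omega_*$. Assume the statement for $l$, write $S=S_l\in[\gamma^4,M]$, and let $W$ be admissible for $l+1$. By mollification we may take $W$ smooth. Choose a dyadic $b\ge\|D_tW\|$ with $\log^{15}M\le\log b\lesssim1$. For a dyadic $h\in[br_l,2^{L/2}r_l]$ set
\[
H=bh,\qquad\rho=b^{C_0}H,\qquad R_1=b\rho,\qquad R_2=b^2\rho,\qquad v=u_{h/b},
\]
where $C_0$ is a large dimensional integer. We shall average over $h$ in the end.

\medskip
\emph{Step 1. Cells.} For every $R_2$-trajectory $y$, divide $[0,T]$ into \emph{slots} $I$ such that
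\[
\operatorname*{osc}_IW(t,y(t))+\int_I\sum_{\rho\le r\le R_2}\ \sup_{B(y,2\sigma^{-3}R_2)}\omega_r\,dt\le b^{-3}.
\]
The mean number of slots can be taken to be at most $b^C$, with $C$ independent of $C_0$. During a slot, an $r$-trajectory with $\rho\le r\le R_2$ that comes within $\sigma^{-3}R_2$ of $y$ moves by at most $C\rho/b$ relative to $y$. Divide $Q_{R_2}(0)$ into cubes $Q$ of side $\rho$. A \emph{cell} is a set $\Gamma=\{(t,y(t)+x):t\in I,\ x\in Q\}$. The oscillation of $W$ on a cell is negligible. Summing over cells and integrating with $R_2^{-d}dy$ gives a partition of unity of space-time.

Let $q=\min(1,\sum_{H\le r\le R_2}q_r)$. Since $|\grad q|\le C/H$ and $\nu\le C\gamma^{-3}\omega_*$, it follows from \eqref{int} that
\begin{equation}\label{qnu}
\iint q\nu\quad\text{is small.}
\end{equation}
Split each slot at the first time, if any, when $\int_{B(y,\ell/8)}f\le\vartheta$. In the later part all $R_2$-trajectories near $y$ are quiet, so $q=1$ on its cells, and we discard it. In the remaining slots, $B(y,\ell/4)$ lies in $\cU$ and no star is born near $y$. Suppose that a living tip is within $dR_2$ of $y$ at some time of such a slot. Apply Lemma \ref{L6} to an $R_2$-trajectory in its cone. This shows that the tip has stayed within $CR_2$ of $y$, and hence has been alive since the slot began.

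\medskip
\emph{Step 2. The front.} For a remaining slot put
\[
F(t)=\{x\in Q_{R_2}(0):\dist(y(t)+x,E(t))\le H,\ q(t,y(t)+x)<1\},\qquad F=\bigcup_{t\in I}F(t).
\]
We claim that $F(t)$ is $H$-thin and that $F$ is $\rho$-thin. Let $x\in F(t)$ and $x'\in Q_{R_2}(0)$ with $x'-x\in\cC(\sigma/2)$ and $|x'-x|\ge CH$. Then $y(t)+x'$ lies in the set $Z(\sigma)$ of a living star, at a scale $r\in[H,R_2]$. Lemma \ref{L6} gives $x'\notin F(t)$. If $|x'-x|\ge C\rho$, then $r\ge\rho$. The $r$-trajectories near $y+x'$ then hardly move relative to $y$. They were clean at the birth of the star, and they accumulate at most $C\gamma^2+b^{-3}<\gamma$ of $\omega_r$ until the slot ends. They are thus quiet throughout the slot, and $x'\notin F$. These cone conditions imply the claim.

A cell is \emph{active} if its cube meets $F$ and the cell meets $E(t)$ at some time. We end it at the supremum of these times. Then $\dist(\cdot,E(t))\le CR_2$ on active cells. The part of $\nu$ outside the active cells is small by \eqref{qnu}. We write $\Sum$ for the sum over active cells integrated with $R_2^{-d}dy$, and $\cE_\Gamma$ for any quantity such that $\Sum\cE_\Gamma$ is small.

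\medskip
\emph{Step 3. A normal that does not depend on time.} We claim that each active cell has a unit vector $n$ and unit vectors $a(t)$ such that $\psi=|\grad v|_*-a(t)\cdot\grad v\,n$ satisfies
\begin{equation}\label{frame}
\Sum\int_\Gamma\psi\le C\big(\mathcal N(h/b)-\mathcal N(R_2)\big)+\text{negligible}.
\end{equation}
We work in the frame that moves with $y$ and use Lemma \ref{L3} twice. Its last two terms are negligible after integration in $y$, since $Y$ has relative volume $\lesssim b_0^{-10}$.

First apply it to $v(t)$ on $Q_{R_2}(0)$, divided into cubes $Q^1$ of side $R_1$. For each $Q^1$ meeting $F$, let $a_t,n_t$ be optimal for $\sx(v(t),Q^1)$, and put $\psi^1=|\grad v|_*-a_t\cdot\grad v\,n_t$. By \eqref{tel}, the integrals of $\psi^1$ over the sets $I\times Q^1$ obey the bound \eqref{frame}. On $Q^1$, the field $V=\int_In_t\,(a_t\cdot v)\,dt$ satisfies
\[
|\grad V|_*\le\int_I|\grad v|_*\,dt=\tr\grad V+\int_I\psi^1\,dt .
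\]
Thus $\sd(V,Q^1)\le\int_{I\times Q^1}\psi^1$, and Lemma \ref{L3} bounds the sum of $\sx(V,Q)$ over the cubes $Q\subset Q^1$ of side $\rho$ that meet $F$. Let $n$ be the second optimal vector for $\sx(V,Q)$. Then
\[
\int_I\Big|\int_Qa_t\cdot\grad v\,n\Big|\,dt\ge s_1\Big(\int_Q\grad V\Big)\ge\int_{I\times Q}\big(|\grad v|_*-\psi^1\big)-\sx(V,Q).
\]
A suitable choice of signs $a(t)=\pm a_t$ gives \eqref{frame}.

\medskip
\emph{Step 4. Reduction to one cell.} Introduce the layer $\mathcal S_h=\{h/b\le\dist(x,E(t))\le bR_2\}$, and put
\[
\mu_\Gamma=\int_\Gamma\mu,\qquad o_\Gamma=\int_{\Gamma\cap\mathcal S_h}\mu,\qquad\psi_\Gamma=\int_\Gamma\psi .
\]
We shall construct $0\le W_\Gamma\le\mathbf 1_\Gamma$ with $|\grad W_\Gamma|\le C/h$ and $\Sum\|D_tW_\Gamma\|\le b^C$, such that
\begin{equation}\label{cell}
\int_\Gamma(1-W_\Gamma)\nu+\frac1S\int_\Gamma W_\Gamma\mu\lesssim\frac{\gamma^2}S(\mu_\Gamma+Lo_\Gamma)+\gamma^{-12}\frac MD\psi_\Gamma+\cE_\Gamma .
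\end{equation}
This suffices. Indeed, the induction hypothesis applies to $\Sum(\inf_\Gamma W)W_\Gamma$. Together with \eqref{frame} and \eqref{cell}, it gives
\[
\iint W\nu\lesssim\frac{\gamma^2}S\iint W(1+L\mathbf 1_{\mathcal S_h})\mu+\gamma^{-12}\frac MD\big(\mathcal N(h/b)-\mathcal N(R_2)\big)+\text{small}.
\]
There are at least $L/3$ values of $h$. Each point lies in $\lesssim1$ of the layers, and the increments of $\mathcal N$ sum to $\lesssim\Delta$. Since $M\Delta/(DL)=K/M$, averaging over $h$ proves the statement for $l+1$. The error inherited from step $l$ is not multiplied by any power of $\gamma^{-1}$, so the exponent in the definition of smallness does not grow with $l$.

\medskip
\emph{Step 5. Cells with $|n\cdot e|<\sigma/10$.} For any cell, the mass of $\nu$ within $3\rho/b$ of the lateral boundary is an $\cE_\Gamma$, because $y$ is uniformly distributed. Let $X\in E(t)$ be a tip further inside, and let $\xi$ be the projection of $\sigma^{-3}He$ onto $n^\perp$. If $|n\cdot e|<\sigma/10$, then $q=1$ on $B(X+\xi,6H)$ by Lemma \ref{L6}. Apply Lemma \ref{L2} b) with $A=a\otimes n$ on $B(X,3H)$, and sum over a maximal $H$-separated set of tips. By \eqref{int} we get $\int_\Gamma\nu\lesssim\gamma^{-3}\psi_\Gamma+\cE_\Gamma$. So \eqref{cell} holds with $W_\Gamma=0$.

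For the other cells we may assume $n\cdot e\le-\sigma/10$, after changing the signs of $a$ and $n$.

\medskip
\emph{Step 6. A balance law.} We need a marker for the fluid that has been eroded. Let $h/b\le r\le h$. Call an $r$-trajectory \emph{attached} at time $t\in I$ if, at some time $t'\ge t$ in $I$, it lies in $Q_r(x)$ for a point $x\in X+\cC(\sigma/2)$ with $r(x)=r$, where $X\in E(t')\cap Q_{R_2}(y(t'))$. Attachment can only be lost as time increases. By Lemma \ref{L6} and Step 1, attached trajectories are quiet and lie within $Ch$ of $E(t)$. Define $\tilde q_r\le q_r$ like $q_r$, using only attached trajectories, and let
\[
g=(1-p/C)\prod_{h/b\le r\le h}(1-\tilde q_r)\in[0,1].
\]
As there are no births, $D_tp\le-\nu$. By the Poincar\'e inequality, the integral of $(D_t\tilde q_r)_+$ is controlled by that of $\mu^r$. The same holds for $\gamma^3\tilde q_r\nu$, up to negligible errors. By \eqref{int}, we have on $\Gamma$
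\begin{equation}\label{Dg}
D_tg\ge\nu/C-(\text{a nonnegative term of mass }\cE_\Gamma).
\end{equation}

From here on $h$ is the unit of length. We set
\[
\tau=\frac SM,\qquad\Lambda_0=\min\Big(S,\frac ML\Big),\qquad\Lambda=\gamma^{-6}\Lambda_0\ge1,
\]
and use the boxes of Lemma \ref{L4}, centered at a variable point $z$. The mean velocity $\bar v(z)$ is a convolution of $v$, and so it is divergence-free. Let $k$ be the probability density proportional to $k_0(\|x\|)$. Let $\zeta$ be a cut-off that moves with the cell, vanishes within $\rho/b$ of its lateral boundary, and equals one beyond the distance $2\rho/b$. Consider
\[
\Phi(t)=\int\zeta\,(1-q)\,A\,(1-e^{-m/\tau})\,dz,\qquad A=1-g*k,\quad m=f*k .
\]
This is the volume of the boxes that contain both uneroded fluid and a good supply of fuel. The integrand is supported in $y(t)+F(t)$. We differentiate it with $\bar D=\partial_t+\bar v\cdot\grad$, using
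\[
\bar D(f*k)(z)=(D_tf)*k\,(z)+\int f(x)\,(\bar v(z)-u(x))\cdot\grad k(z-x)\,dx
\]
and the same identity for $g$. We claim that this yields
\begin{equation}\label{bal}
\iint\zeta(1-q)\Big((1-e^{-m/\tau})\,\nu*k+\frac A\tau e^{-m/\tau}\,c*k\Big)\lesssim\cT+\cE_\Gamma,
\end{equation}
where
\[
\cT=\iint\zeta(z)\int\Big(g(x)+\frac{e^{-m(z)/\tau}}\tau f(x)\Big)\|v(x)-\bar v(z)\|\,k(z-x)\,dx\,dz\,dt .
\]
The left-hand side comes from \eqref{Dg} and \eqref{H1}, and $\cT$ comes from \eqref{k0}. The field $j$, the differences $u-v$ and the term $b_0^{-1}$ in \eqref{k0} have negligible effect. So does replacing $\bar v$ by $u$ in $\bar D\zeta$ and $\bar Dq$, since $\zeta$ and $q$ vary on scales at least $H$. Three terms remain.

(i) \emph{The initial value of $\Phi$.} Since $|F(t)|\le CHR_2^{d-1}$, its sum over cells is at most $b^CH/R_2$. This is negligible for large $C_0$.

(ii) \emph{The term $D_t\zeta=(u-\dot y)\cdot\grad\zeta$.} The Sobolev inequality bounds the integral of $|u-\dot y|$ over $y+F(t)$ by $C|F(t)|^{1/d}\int_{Q_{R_2}(y)}\mu$. The total is at most $Cb^3(H/R_2)^{1/d}K$, which is also negligible.

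(iii) \emph{The negative part of $D_tq$.} The motion of the quiet trajectories relative to the fluid contributes at most $C\sum_r\iint\mu^r$, by the Poincar\'e inequality. In addition, a trajectory $y'$ may cease to be quiet at the end of a period. Since $1-e^{-m/\tau}\le m/\tau$, this contributes at most $Cf_{2r}(y')/\tau$. By Lemma \ref{L5} the total is $\lesssim S^{-1}\sum_r\iint\beta_r$ plus a negligible amount, and this is small.

This proves \eqref{bal}.

\medskip
\emph{Step 7. Estimate of $\cT$.} The decisive fact is that there is almost nothing below a point near a tip. If $\dist(x,E(t))\le Ch/b$, then all of $x+\cK$ outside a ball of radius $Ch/b$ lies in $X+\cC(\sigma/2)$ for some tip $X$. There $g$ vanishes, and $f$ is controlled by Lemma \ref{L6}. Hence
\begin{equation}\label{exp}
\int_{\cK}(f+g)(x+\xi)\,|\xi|^{1-d}\,d\xi\lesssim\gamma^{10}/M .
\end{equation}
At all other points the left-hand side is bounded, and the integral of $|\grad v|\le\mu_{h/b}$ over the relevant ones is at most $o_\Gamma$. By Fubini's theorem,
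\begin{equation}\label{own}
\iint\zeta\ \big((f+g)\,I|\grad v|\big)*k\lesssim o_\Gamma+\gamma^{10}\mu_\Gamma/M .
\end{equation}
By \eqref{pa}, \eqref{pd} and \eqref{own}, the contribution of $g$ to $\cT$ is $\lesssim o_\Gamma/\Lambda+\gamma^{10}\mu_\Gamma/M+\Lambda\psi_\Gamma$.

For the contribution of $f$, we set
\[
\delta=\frac{\Lambda_0D^{d-1}}M\le1,\qquad\lambda=\max\Big(1,\frac{\delta M}{\gamma^2L}\Big)\le\Lambda .
\]
In the box centered at $z$, let $\bar f(x')=\int fk_0(\|x\|)\,dx_d$, and call the column over $x'$ \emph{light} if $\bar f(x')\le\delta$. We use \eqref{pb} on light columns and \eqref{pa} on the others. The terms with $J$ and $\bar J$ are together controlled by \eqref{pd} with $G=\min(1,\bar f/\delta)$, for which $\int G\le Cm/\delta$. Up to a negligible error they give $\Lambda(m/\delta)^{1/(d-1)}\langle\psi\rangle$. The minimum in \eqref{pa} is estimated either by \eqref{own} or by $m\langle|\grad v|\rangle$.

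On the light columns, the integral of $fk_0$ against any translate of $|\xi|^{1-d}\mathbf 1_{\cK}$ is at most $C\delta\log(2/\delta)\lesssim\delta$. So the term $\lambda I\psi$ contributes $\lesssim\lambda\delta\langle\psi\rangle$. Combining the same bound with \eqref{exp}, we see that on light columns the part of \eqref{own} involving $f$ holds with $\delta o_\Gamma$ in place of $o_\Gamma$. The factor $e^{-m/\tau}$ allows us to replace powers of $m$ by powers of $\tau$. Altogether,
\[
\cT\lesssim\Big(\frac1\Lambda+\frac\delta{\lambda\tau}\Big)o_\Gamma+\frac1\Lambda\min\Big(\frac{o_\Gamma}\tau,\mu_\Gamma\Big)+\frac{\gamma^{10}}S\mu_\Gamma+\Big(\Lambda+\frac{\lambda\delta}\tau+\frac\Lambda\tau\Big(\frac\tau\delta\Big)^{\frac1{d-1}}\Big)\psi_\Gamma+\cE_\Gamma .
\]

The parameters were chosen for this inequality. The first bracket is at most $2\gamma^2L/S$. The second term is at most $\gamma^6\mu_\Gamma/S$ if $S\le M/L$, and at most $\gamma^6Lo_\Gamma/S$ otherwise. Next, $\Lambda\le\gamma^{-6}M/D$. Since $\delta/\tau\le D^{d-1}$, $\delta\le D^{d-1}/L$ and $L^2=D^{2d-1}$, we also have
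\[
\frac{\lambda\delta}\tau\le D^{d-1}+\frac{MD^{2d-2}}{\gamma^2L^2}\le\frac{2M}{\gamma^2D},\qquad\frac\Lambda\tau\Big(\frac\tau\delta\Big)^{\frac1{d-1}}=\frac M{\gamma^6D}\Big(\frac{\Lambda_0}S\Big)^{\frac{d-2}{d-1}}\le\frac M{\gamma^6D}.
\]
Thus $\cT$ is bounded by the right-hand side of \eqref{cell}.

\medskip
\emph{Step 8. Proof of \eqref{cell}.} Let $\tilde k\le Ck$ be a standard even mollifier in the box coordinates, supported in $\{\|x\|\le1/4\}$. During the lifetime of the cell we define
\[
W_\Gamma=(\zeta e^{-m/\tau})*\tilde k .
\]
The bound on $\grad W_\Gamma$ is clear. The measure $D_tW_\Gamma$ consists of two jumps, a term coming from $D_t\zeta$, and terms bounded by a power of $M$ times local averages of $c$, $|j|/h$ and $\mu$. As $\iint c\le1$, we obtain $\Sum\|D_tW_\Gamma\|\le b^C$.

By \eqref{qnu} and the first term in \eqref{bal}, we have $\int_\Gamma(1-W_\Gamma)\nu\lesssim\cT+\cE_\Gamma$. It remains to estimate
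\[
\int_\Gamma W_\Gamma\mu=\iint\zeta e^{-m/\tau}\,\mu*\tilde k .
\]
We split the domain into three parts, using a small dimensional constant $c_0$. The part where $q\ge1/2$ is an $\cE_\Gamma$, by \eqref{int}. Where $q<1/2$ and $A\ge c_0$, we use $\mu\le Mc+w$ and the second term in \eqref{bal}. Since $M\tau=S$, this part is $\lesssim S(\cT+\cE_\Gamma)+\cE_\Gamma$.

Where $A<c_0$, we first replace $\mu$ by $|\grad v|$. This costs an $\cE_\Gamma$, because $\mu_{h/b}-|\grad v|\ge0$ has integral $\lesssim\Delta$ by \eqref{H3}. In such a box, the integral of $gk$ over $\{x_d\le-3/8\}$ is at least $1/C$. We may therefore average \eqref{pc} against $gk$. By \eqref{own} and \eqref{pd}, the third part is
\[
\lesssim o_\Gamma+\gamma^{10}\mu_\Gamma/M+\Lambda^2\psi_\Gamma+\cE_\Gamma .
\]
Now divide by $S\ge\gamma^4$, and note that $\Lambda^2/S\le\gamma^{-12}M/D$. We may assume $\eta$ so small that $\gamma^2L\ge1$. This proves \eqref{cell}, and with it Propositions \ref{P2} and \ref{P1}.
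\end{proof}

\section{Stability, regularity and mixing. Proofs of Theorems \ref{T1}--\ref{T4}}\label{S5}

\begin{proof}[Proof of Theorem \ref{T1}]
It suffices to treat smooth velocities and small $\eps$. Let $N=\lfloor\frac14\log_2\frac1\eps\rfloor$ and $M=N^{\alpha_d}$. With the parameters \eqref{par}, this means $N=M^2/D$, and hence $KL/N=\Delta$. We may assume $K\le M$, since otherwise the estimate is trivial. If $\eta$ is small enough in terms of $d$ and $\alpha$, every small quantity is at most $CKN^{-\alpha}$.

Averaging $\theta_0$ over dyadic cubes of side $2^{-N}$ changes both solutions by at most $C[\theta_0]_{\eps^{1/4}}$ in $L^1$. By linearity and the layer cake formula, we may thus assume that $\theta_0=\mathbf 1_A$, where $A$ is a union of such cubes.

\medskip
\emph{Construction of the fuel.} Put $J=\lfloor N/L'\rfloor$, $\ell_k=2^{-2N-kL'}$ for $0\le k\le J$, and $\vartheta=2^{-3dN}$. Let $\pi$ be nondecreasing and Lipschitz, equal to $0$ on $[0,\vartheta/2]$ and to $1$ on $[\vartheta,\infty)$. For $f\ge0$ define $m_k(z)=\int_{B(z,\ell_k)}f$, $\pi_k=\pi(m_k)$, $\pi_{J+1}=0$, and
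\[
\lambda[f](x)=\frac1M\sum_{k=0}^J\int_{B(x,\ell_k)}\frac{\pi_k-\pi_{k+1}}{m_k}\,|\grad u^1|\,dz\ge0 .
\]
The numerator vanishes when $m_k\le\vartheta/2$, so $\lambda$ is bounded and Lipschitz on $L^\infty$. A contraction argument gives solutions $0\le f^i\le\theta^i$ of
\[
\partial_tf^i+u^i\cdot\grad f^i=\kappa_i\div\grad f^i-\lambda[f]f^i,\qquad f=\tfrac12(f^1+f^2),\qquad f^i(0)=\mathbf 1_A .
\]
The $k$-th term of $\lambda[f]f$ arises from $M^{-1}(\pi_k-\pi_{k+1})|\grad u^1|$ by moving mass over distances at most $\ell_k$. In particular, $\iint\lambda[f]f\le K/M$.

\medskip
\emph{Choice of the window.} The quantities $\iint(\pi_k-\pi_{k+1})|\grad u^1|$ are nonnegative and sum to at most $K$. The increments of $\iint|\grad u^1_{\ell_k}|$ and of $\iint|\grad u^1_{\ell_k}|_*$ from $k$ to $k+1$ are nonnegative and sum to at most $CK$. We choose $k<J$ for which all three are at most $CK/J\lesssim\Delta$, and set
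\[
\ell=\ell_k,\qquad\ell_-=\ell_{k+1},\qquad u=u^1_{\ell_-},\qquad w=\big((\pi_k-\pi_{k+1})|\grad u^1|\big)_{\ell_-}.
\]
Then \eqref{H3} holds, the additional mollification costing only $CK\ell_-/\ell$.

Let $c$ be obtained from $\lambda[f]f$ by replacing the terms of index larger than $k$ with $M^{-1}(\pi_{k+1}|\grad u^1|)_{\ell_-}$. This moves mass by at most $C\ell_-$, so $c-\lambda[f]f=\div j_0$ with $\iint|j_0|\le C\ell_-$. Near points of $\cU$ we have $\pi_k=1$, which gives \eqref{H2}. Finally, \eqref{H1} holds with
\[
j=j_0+\frac12\sum_i\big((u-u^i)f^i+\kappa_i\grad f^i\big).
\]
Here we use the energy estimate $\iint\kappa_i|\grad f^i|\le\sqrt{\kappa_iT}$, the bound $\iint|u-u^1|\le CK\ell_-$, and $\eps\le\ell_-$.

\medskip
\emph{Conclusion.} Proposition \ref{P1} provides $r\ge2^{-3N}$ such that $G=\{f_r(T)\le1/M\}$ has measure at least $1-|A|$, up to a small error. The function $g=\frac12(\theta^1+\theta^2)(T)$ satisfies $\int g=|A|$ and $\|g-f(T)\|_{L^1}\le K/M$. Therefore
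\[
\int_Gg_r\le\frac{2K}M,\qquad\int_{\T^d\setminus G}(1-g_r)=1-|G|-|A|+\int_Gg_r ,
\]
and so $\int g_r(1-g_r)$ is small. Let $\chi$ be the kernel of two successive averages over cubes of side $r$. Then $\int g_r(1-g_r)=\iint g(x)(1-g(x'))\chi(x-x')\,dx\,dx'$. For $i,i'\in\{1,2\}$ we have
\[
|\theta^i(T,x)-\theta^{i'}(T,x')|\le4g(x)(1-g(x'))+4g(x')(1-g(x)).
\]
Hence both $\theta^i(T)$ are within a small $L^1$ distance of $\theta^1(T)*\chi$. This function is $C/r$-Lipschitz, and $|z|/r\le2^{-N}$. This proves the estimate.

\medskip
\emph{Equal diffusivities.} Let $\kappa_1=\kappa_2=\kappa$ be arbitrary, and let $B_t$ be a Brownian motion with generator $\kappa\div\grad$. Let $\tilde\theta^i$ solve the equation without diffusion for the velocity $u^i(t,\cdot+B_t)$. Then $\theta^i(T,x)=\mathbb E\,\tilde\theta^i(T,x-B_T)$. Translations change neither the cost nor $\|u^1-u^2\|_{L^1}$. We apply the case without diffusion to each path and take expectations.
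\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Plancherel's theorem, $\|\theta\|_{B^{\log,a}}^2$ is comparable to $\sum_{k\ge1}k^{2a-1}\|\theta-\theta_{2^{-k}}\|_{L^2}^2$; compare \cite[Lemma 1]{MS}. For given $k$, split $\theta_0$ into $(\theta_0)_s$, with $s=2^{-\lceil k/8\rceil}$, and a remainder. The first part is $C\|\theta_0\|_{L^\infty}/s$-Lipschitz, and we apply Theorem \ref{T1} to it with equal velocities and diffusivities. The $L^2$ norm of the remainder does not increase in time. Thus
\[
\|\theta(T)-\theta(T)_{2^{-k}}\|_{L^2}^2\le C\min(1,Kk^{-\alpha})\|\theta_0\|_{L^\infty}^2+C\|\theta_0-(\theta_0)_s\|_{L^2}^2 .
\]
Multiplying by $k^{2a-1}$ and summing gives the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The energy inequality for $\theta^\kappa$ and the conservation of $\|\theta\|_{L^2}$ give
\[
2\kappa\int_0^T\|\grad\theta^\kappa\|_{L^2}^2\,dt\le\|\theta(T)\|_{L^2}^2-\|\theta^\kappa(T)\|_{L^2}^2 .
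\]
Both terms in the theorem are therefore at most $2\|\theta_0\|_{L^\infty}\|\theta^\kappa(T)-\theta(T)\|_{L^1}$. We apply Theorem \ref{T1} with $\eps=\sqrt{\kappa T}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Let $|\log\eps|=CK^{1/\alpha}$ with a large constant $C=C(d,\alpha,\theta_0)$. For a standard mollifier $\zeta_\eps$, Theorem \ref{T1} gives $\|\theta(T)-\theta(T)*\zeta_\eps\|_{L^2}\le\frac12\|\theta_0\|_{L^2}$. Hence
\[
\tfrac12\|\theta_0\|_{L^2}\le\|\theta(T)*\zeta_\eps\|_{L^2}\le C\eps^{-1}\|\theta(T)\|_{\dot H^{-1}},
\]
which is the first claim. For the second, let $\theta_0$ be the indicator function of the half torus. The hypothesis implies $[\theta(T)]_\eps\ge1/3$, and Theorem \ref{T1} applies again.
\end{proof}

\end{document}
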